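\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\fL}{{\mathfrak L}}
\newcommand{\Rt}{\widetilde R}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Var}{\operatorname{Var}}
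\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof:} }

\begin{document}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title[A Torelli Theorem for Gorenstein Singularities]
{A Torelli Theorem for Gorenstein Singularities Fibered by Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smoothing of a reduced Gorenstein curve singularity, in any
embedding dimension and over any normal base, is determined by the homology of
its Milnor fiber, with intersection form and variation, together with its
Brieskorn lattice. In particular, a normal Gorenstein singularity of any
dimension is determined by the vanishing periods of a general fibration by
curves. An example shows that the Gorenstein hypothesis cannot be omitted.
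\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

When a curve singularity is smoothed, the relative holomorphic forms on the
total space can be integrated over the cycles of the Milnor fiber. These periods
make up the Brieskorn lattice \cite{Br}. For a plane curve their leading terms
give Steenbrink's mixed Hodge structure (MHS) on the vanishing cohomology
\cite{St}, which forgets a large part of the analytic type. Kaenders \cite{Ka}
constructed a finer invariant from iterated integrals, the MHS on the nearby
fundamental group, and showed that it recovers a modulus which the vanishing
cohomology loses. One would like to have a period mapping that loses nothing.

For isolated hypersurface singularities M.~Saito \cite{Sa} proved an
infinitesimal Torelli theorem for the full Brieskorn lattice. Hertling
conjectured in 1993 that this lattice, together with the Milnor lattice and the
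Seifert form, determines the function up to right-equivalence; the marked form
of the conjecture is \cite[Conjecture 5.3]{He11}. The published cases include
the singularities of modality at most two \cite{GH} and the Brieskorn--Pham
singularities with coprime exponents \cite{He98}. Their proofs use normal forms
and an explicit knowledge of the automorphisms of the Milnor lattice. Neither is
available for curves of arbitrary embedding dimension. There are also Torelli
theorems for singular projective curves, for instance \cite{CV} and \cite{APP}
in the nodal case. They start from a theta divisor, and an open Milnor fiber
does not come with one.

Thus we are led to ask: {\sf Is a smoothing of a curve singularity determined by
the periods of its vanishing cycles?}

We show that the answer is yes for every reduced Gorenstein curve singularity
(Theorem \ref{main}). The base of the smoothing may be any normal germ, and
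nothing is assumed about the topological type, the number of branches or the
monodromy. Moreover, every isomorphism of period data is induced, up to sign, by
an isomorphism of smoothings. Every normal Gorenstein singularity is the total
space of such a smoothing. For example, a normal Gorenstein surface singularity
is determined by the period data of any one function on it with reduced zero
fiber. The special case of a smooth surface is Hertling's conjecture for plane
curves. We do not prove his conjecture in more variables, since there our
invariant belongs to a fibration by curves and not to a single function.

The idea is the following. In Section \ref{S1} we embed the smoothing in a
family of compact curves. The period matrix $\Omega$ of that family depends on
the embedding. In Section \ref{S2} we find that, along an arc in the base, the
Brieskorn lattice determines $\Omega$ up to a symmetric tensor which is
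holomorphic on the Lie algebra of the relative Jacobian. By the heat equation,
such an error changes each limit of the theta function by a heat flow with
constant coefficients. This flow moves the theta divisor, but it does not change
the differential operators with constant coefficients that annihilate the limit.
They define a finite scheme, which is therefore an invariant of the periods.

In Section \ref{S3} we compute these schemes from Pl\"ucker coordinates of
fractional ideals. The simplest ones come from the two kinds of linear subspaces
of a Grassmannian. In Section \ref{S4} this allows us to recognize, up to one
sign, local analogues of the loci $W_{g-1}$ and $W_{g-2}$ of a Jacobian, and
from them the Abel curve. In Section \ref{S5} we obtain a map from one smoothing
to the compactified Jacobian of the other and lift it to the desired
isomorphism. Section \ref{S6} contains the applications and the example.

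Several ingredients are classical. The recovery of a curve from the translates
of $W_{g-2}$ contained in $W_{g-1}$ comes from the proofs of Torelli's theorem
by Weil \cite{We} and Martens \cite{Ma}. The heat equation was brought to bear
on the period mapping by Andreotti and Mayer \cite{AM}. The description of
degenerate theta functions as Pl\"ucker coordinates is Sato's theory of tau
functions; see \cite{SW}, and \cite{ACL} for rational Gorenstein curves. The
last step uses the Abel map of Altman and Kleiman \cite{AK}.

\section{The Period Data of a Smoothing}\label{S1}

\subsection{The Setting}

By a {\it smoothing} we mean a flat map of complex space germs
\[
f:(X,0)\longrightarrow (S,0),
\]
where
\begin{itemize}
\item $S$ is normal,
\item $C=f^{-1}(0)$ is a reduced curve,
\item the fibers over $S^*=S\setminus D$ are smooth, for a nowhere dense
analytic subset $D$ that contains the singular locus of $S$.
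\end{itemize}
We use Milnor representatives and shrink $S$ freely. The critical locus of $f$
is finite over $D$, so it has codimension at least two in $X$. By Serre's
criterion $X$ is normal. An {\it arc} is a holomorphic germ
$(\Delta,0)\to(S,0)$ from a disk that maps $\Delta\setminus\{0\}$ to $S^*$. The
pull-back of $f$ along an arc is again a smoothing.

Let $(R,\m)$ be the local ring of $C$ at $0$ and $\Rt$ its normalization. Let
$r$ be the number of branches and $\delta=\dim\Rt/R$. The Milnor fiber $F=X_s$,
$s\in S^*$, is a connected surface with $r$ boundary circles, and
$H_1(F)=H_1(F;\Z)$ has rank $\mu=2\delta-r+1$ (see \cite{BG}).

\subsection{The Main Theorem}

The boundaries of the fibers form a trivial family over all of $S$. So each loop
in $S^*$ has a geometric monodromy that is the identity on $\partial F$.

\begin{definition}
The {\it period data} of $f$ consist of
\begin{enumerate}
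\item the local system $H_1(X_s)$ on $S^*$ with its intersection form;
\item for each loop in $S^*$, the variation
$\Var:H_1(F,\partial F)=H_1(F)^\vee\to H_1(F)$;
\item the {\it Brieskorn lattice} $\Lambda$, which is the $\OO_{S,0}$-module of
germs of the sections $s\mapsto[\theta|_{X_s}]\in H^1(X_s;\C)$, where $\theta$
runs through the stalk at $0$ of the relative dualizing sheaf $\omega_{X/S}$.
\end{enumerate}
An {\it isomorphism of period data} is an isomorphism of the local systems that
preserves the intersection forms, the variations and the Brieskorn lattices.
\end{definition}

\begin{theorem}\label{main}
Let $f:(X,0)\to(S,0)$ and $f':(X',0)\to(S,0)$ be smoothings, and assume that the
curve $f^{-1}(0)$ is Gorenstein. Let $\varphi:H_1(F')\to H_1(F)$ be an
isomorphism of period data. Then there is an isomorphism
$\psi:(X',0)\to(X,0)$ with
\[
f\circ\psi=f'\qquad\text{and}\qquad\psi_*=\pm\varphi .
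\]
\end{theorem}

If $\mu=0$, then both curves are smooth, because $\delta\ge r-1$, and the
theorem is clear. From now on $\mu>0$. We fix $\varphi$ and mark all objects
belonging to $f'$ with a prime. The Gorenstein hypothesis is not used before
\ref{abel}.

\subsection{A Compactification}

Choose a coordinate on each normalized branch of $C$ and extend it to a
holomorphic function on $X$ near a small annulus of that branch. Together with
$f$ it identifies a neighbourhood of the annulus with
$(\text{annulus})\times S$. Embed the $r$ coordinate disks disjointly in
$\PP^1$, and let $U\subset\PP^1$ be the complement of the $r$ closed disks
surrounded by the annuli. Cut $X$ off outside the annuli and glue it to
$U\times S$. We get a proper flat family
\[
\pi:Y=X\cup(U\times S)\longrightarrow S .
\]
Its central fiber $Y_0$ has normalization $\PP^1$ and the single singular point
$(C,0)$, so it has arithmetic genus $\delta$. Two points of $U$ outside the
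annuli give disjoint sections $\sigma$ and $\sigma_1$. As $\OO(\sigma)$ is ample
on $Y_0$, we may assume that $\pi$ is projective with integral fibers.

Write $\omega=\omega_{Y/S}$ and $E=(\pi_*\omega)_0$. This module is free of rank
$\delta$, and the formation of $\pi_*\omega(k\sigma)$, $k\ge0$, commutes with
base change. The Lie algebra of $J=\Pic^0(Y/S)$ is $E^\vee$. We normalize the
exponential map $\exp:E^\vee\to J$ so that it induces the usual isomorphism
$E_s^\vee/H_1(Y_s)\cong J_s$ for $s\in S^*$. The central fiber is the affine
group $J_0=\Rt^\times/R^\times$, with Lie algebra $\g=\Rt/R$.

\begin{fact}[{\cite[\S8]{AK}}]\label{AKfact}
The torsion-free sheaves of rank one and degree zero on the fibers of $\pi$ have
a fine moduli space $\bar J$. It is projective over $S$ and contains $J$ as an
open subset. If $C$ is Gorenstein and $n\ge2\delta-1$, then the Abel map
$\operatorname{Hilb}^n(Y/S)\to\bar J$, $Z\mapsto{\mathcal I}_Z(n\sigma)$, is
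smooth.
\end{fact}

A section of $\omega(k\sigma)$ has no residue along $\sigma$, so it has a class
in $H^1(Y_s;\C)$ for $s\in S^*$. Let $\HH$ be the $\OO_{S,0}$-module of all these
classes, for all $k$. It contains $E$. By Riemann's bilinear relation the
intersection product on $\HH$ is
\begin{equation}\label{res}
\langle\theta_1,\theta_2\rangle=\pm2\pi i\,\Res_\sigma(g_1\theta_2),\qquad
\text{where }dg_1=\theta_1\text{ near }\sigma .
\end{equation}
In particular it takes values in $\OO_{S,0}$.

\begin{lemma}\label{restrict}
The restriction of $\HH$ to the Milnor fibers is $\Lambda$. Consequently
$\varphi$ induces an isomorphism of period data after pull-back along any arc.
\end{lemma}

\pf Let $\theta$ be a section of $\omega$ on a small Milnor neighbourhood $X_1$.
Cover $Y$ by $X_1$ and an open set $U_1$ such that $X_1\cap U_1$ consists of $r$
copies of $(\text{annulus})\times S$. The periods of $\theta$ around these
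annuli are holomorphic on $S$ and have sum zero. Every differential on $\PP^1$
with at most simple poles at the $r$ points over $0$ is a section of
$\omega_{Y_0}$. By Nakayama's lemma some element of $E$ therefore has the same
$r$ periods as $\theta$. After subtracting it we have $\theta=dg$ on
$X_1\cap U_1$.

For $S$ Stein and $k$ large, $H^1(Y,\OO(k\sigma))=0$. So $g=g_1-g_2$, with $g_1$
holomorphic on $X_1$ and $g_2$ a section of $\OO(k\sigma)$ on $U_1$. The forms
$\theta-dg_1$ and $-dg_2$ glue to a section of $\omega(k\sigma)$. This proves
the first assertion. The second follows because $\HH$ commutes with base
change. \qed

\begin{lemma}\label{extend}
We have $r=r'$ and $\delta=\delta'$, and $\varphi$ extends to an isomorphism of
symplectic local systems $H_1(Y'_s)\to H_1(Y_s)$.
\end{lemma}

\pf The boundary circles span the radical of $H_1(F)$, which has rank $r-1$.
This gives the two equalities. Since $F$ and its complement in $Y_s$ are
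connected, $H_1(F)$ embeds in $H_1(Y_s)$ as the orthogonal complement of this
radical. Choose a basis $a_1,\dots,a_{r-1}$ of the radical of $H_1(F')$ and a
symplectic basis $a_i,b_i$, $r\le i\le\delta$, of a complement. These classes
can be completed to a symplectic basis of $H_1(Y'_s)$, and their images under
$\varphi$ to one of $H_1(Y_s)$. This defines the extension. The monodromy of a
loop is $x\mapsto x+\Var(\langle x,\cdot\rangle|_{H_1(F)})$, so the extension
commutes with it. \qed

\medskip
From now on we identify $H_1(Y'_s)$ with $H_1(Y_s)$ by such an extension.

\section{Period Matrices along an Arc}\label{S2}

In \ref{semi} and \ref{compare} the base is a disk with coordinate $t$, and
$\OO=\C\{t\}$. We replace $t$ by a root of $t$ whenever necessary, without
changing notation.

\subsection{Semistable Reduction}\label{semi}

After such a base change there is a modification $Y^{ss}\to Y$, an isomorphism
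away from $0$, whose central fiber is reduced and nodal. We may assume that the
normalization $\PP^1$ of $Y_0$ is a component and meets the rest in $r$ nodes.
Their vanishing cycles are the boundary circles of $F$. If $T$ is the monodromy
on $H_1(Y_t)$, the vanishing cycles of all nodes span the image of $T-1$ over
$\Q$.

Choose a symplectic basis $a_i,b_i$ of $H_1(Y_t)$ such that $a_1,\dots,a_{r-1}$
span the radical of $H_1(F)$ and the span of all the $a_i$ contains the image of
$T-1$. The same basis serves for $Y'$. We use the following standard facts about
nodal degenerations (see \cite[Ch.~III]{Fay} and \cite{Sch}). The
$a$-normalized differentials $v=(v_1,\dots,v_\delta)^t$ form a basis of the
sections of $\omega_{Y^{ss}/\Delta}$, and their matrix of $b$-periods is
\begin{equation}\label{orbit}
\Omega(t)=\frac{\log t}{2\pi i}\,N+\Omega_0(t).
\end{equation}
Here $N$ is the integral positive semidefinite matrix given by $T-1$, the matrix
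$\Omega_0$ is holomorphic at $0$, and $\Imag\Omega_0(0)$ is positive definite on
$\ker N$. Since $N=N'$, the difference
\[
\Xi:=\Omega'-\Omega
\]
is holomorphic at $0$.

\subsection{Comparison of the two Period Matrices}\label{compare}

The $v_i$ are sections of the reflexive sheaf $\omega$ away from $0$, so they
lie in $E$. Choose a basis $e=(e_1,\dots,e_\delta)^t$ of $E$ and write
\[
v=Qe,\qquad \fL=Q\,\OO^\delta\subset\OO^\delta,\qquad
\fL^\vee=(Q^t)^{-1}\OO^\delta\supset\OO^\delta .
\]
The point $\exp z$ of $J_t$, with $z\in E_t^\vee=\C^\delta$, is the class of
$Qz$ in $\C^\delta/(\Z^\delta+\Omega\Z^\delta)$. If $Nn=0$, then $n^tv$ has no
residues on the semistable fiber, so it vanishes on the component $\PP^1$. Thus
\begin{equation}\label{kerN}
Nn=0\quad\Longrightarrow\quad n^tQ(0)=0 .
\end{equation}

We record a cohomology class by its vectors of $a$-periods and $b$-periods.

\begin{lemma}\label{Hform}
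$\HH=\{(\alpha,\Omega\alpha+\beta)\mid\alpha\in\fL^\vee,\ \beta\in\fL\}$.
\end{lemma}

\pf The elements of $E$ give the pairs $(\alpha,\Omega\alpha)$ with
$\alpha\in\fL^\vee$. Let $g$ be any principal part along $\sigma$ with
coefficients in $\OO$. The sheaf $\omega_{Y^{ss}/\Delta}(\sigma)$ has no $H^1$,
so there is a differential on $Y^{ss}$ with principal part $dg$ and no other
pole. Subtracting an $\OO$-linear combination of the $v_i$, we make its
$a$-periods zero. These differentials and $E$ generate $\HH$. By \eqref{res}
their $b$-periods are $\pm2\pi i\,Q\Res_\sigma(ge)$. As $Y_0$ is irreducible,
the germs of the $e_j|_{Y_0}$ at $\sigma(0)$ are linearly independent. So
$\Res_\sigma(ge)$ runs through all of $\OO^\delta$. \qed

\begin{proposition}\label{QBQ}
We have $\fL=\fL'$ and $\HH=\HH'$. Moreover
\[
\Xi=QBQ^t
\]
for a symmetric matrix $B$ that is holomorphic at $0$.
\end{proposition}

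\pf By Lemma \ref{restrict}, $\Lambda$ arises from $\HH$ by forgetting the
periods over $b_1,\dots,b_{r-1}$. So $\Lambda=\Lambda'$ implies
$\fL^\vee=\fL'^\vee$, and hence $\fL=\fL'$. It also implies that, for
$\alpha\in\fL^\vee$, the vector $\Xi\alpha$ agrees with an element of $\fL$
except in the first $r-1$ coordinates.

The first $r-1$ coordinates of an element of $\fL^\vee$ are boundary periods, so
they lie in $\OO$. Therefore $\fL^\vee=\OO^{r-1}\oplus\fL_1$, where $\fL_1$
consists of the elements whose first $r-1$ coordinates vanish. We have just seen
that the symmetric form $\Xi$ takes values in $\OO$ on $\fL_1\times\fL^\vee$. It
does so on $\OO^{r-1}\times\OO^{r-1}$ because it is holomorphic. Hence it does
so on $\fL^\vee\times\fL^\vee$. This says that $B=Q^{-1}\Xi(Q^t)^{-1}$ is
holomorphic and that $\Xi\fL^\vee\subset\fL$. Now Lemma \ref{Hform} gives
$\HH=\HH'$. \qed

\medskip
We shall always use the basis $e'=Q^{-1}v'$ of $E'$, so that $Q'=Q$. The bases
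$e$ and $e'$ identify both $\g$ and $\g'$ with $\C^\delta$.

\begin{corollary}\label{global}
Over an arbitrary normal base $S$ we have $E\subset\HH'$.
\end{corollary}

\subsection{Appendix}

The passage from arcs to the whole base is a routine extension argument.

\medskip\noindent{\bf Proof of \ref{global}:} Let $\eta\in E$ and
$\theta'\in\HH'$. The function $\chi=\langle\eta,\theta'\rangle$ is holomorphic
on $S^*$. By Proposition \ref{QBQ} and \eqref{res}, its pull-back to any arc is
holomorphic at $0$. Resolve $S$ so that the preimage of $D$ has normal
crossings. At a point over $0$ choose coordinates $s_j$ such that this preimage
lies in the coordinate hyperplanes, and expand $\chi=\sum\chi_Is^I$ as a Laurent
series. Restrict it to the arcs $s_j=c_jt^{k_j}$, with $k_j>0$ and arbitrary
small $c_j\ne0$. We find that $\chi_I=0$ whenever $\sum k_jI_j<0$. As the $k_j$
are arbitrary, no negative exponent occurs. Since the resolution is proper,
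$\chi$ is bounded near $0$, and since $S$ is normal, $\chi\in\OO_{S,0}$.

Principal parts without residue along $\sigma'$ can be prescribed at will. As in
Lemma \ref{Hform}, we find $\delta$ elements of $\HH'$ that are dual to a basis
of $E'$ under \eqref{res}. Together with that basis they are $2\delta$ elements
of $\HH'$ whose intersection matrix is invertible over $\OO_{S,0}$. By the first
part, $\eta$ is a combination of them with coefficients in $\OO_{S,0}$. \qed

\section{Fractional Ideals and Tau Functions}\label{S3}

This section concerns only the central fiber.

\subsection{The Finite Scheme of a Fractional Ideal}

A {\it fractional ideal} is a finitely generated $R$-submodule $M$ of the total
ring of fractions that contains a non-zero-divisor. Let $I_M$ be the largest
$\Rt$-module contained in $M$, and put
\[
c(M)=\dim M/I_M,\qquad c^*(M)=\dim \Rt M/M .
\]
Both numbers depend only on the isomorphism class of $M$.

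Choose fractional ideals $I\subset M\subset L$ such that $I$ and $L$ are
$\Rt$-modules. Let $k=\dim M/I$, and let $P\in\bigwedge^k(L/I)$ be a Pl\"ucker
vector of $M/I$. The elements of $\Rt$ act on $\bigwedge^k(L/I)$ by commuting
derivations, and $P$ is an eigenvector for those of $R$. Identify $\g$ once and
for all with a linear complement of $R$ in $\Rt$. Define
\[
V(M)=\Sym(\g)\cdot P,\qquad
Z(M)=\Spec\big(\Sym(\g)/\operatorname{Ann}P\big)\subset\g^\vee .
\]
The elements of $R$ act on $V(M)$ by scalars, and $Z(M)$ is a finite scheme of
length $\dim V(M)$. Enlarging $L$ has no effect, and shrinking $I$ twists $V(M)$
by a character. So, up to translation, $Z(M)$ depends only on the isomorphism
class of $M$.

For $h=h_0+h_1\in R\oplus\g$ let $\ell_h=h_0(0)+h_1$, an affine linear function
on $\g^\vee$. The rule $\ell_h\mapsto h$ defines a closed embedding
\[
\Sigma:=\Spec(\Rt/\m\Rt)\subset\g^\vee .
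\]
Call a finite subscheme of $\g^\vee$ {\it linear} if the affine linear functions
span its coordinate ring. The scheme $\Sigma$ is linear, and so are the
translates of its subschemes.

\begin{proposition}\label{linear} \mbox{}
\begin{enumerate}
\item $c(M)=0$ if and only if $Z(M)$ has length one.
\item $Z(\C+\m\Rt)$ is a translate of $\Sigma$.
\item If $Z(M)$ is linear, then it lies in a translate of $\Sigma$ or of
$-\Sigma$.
\item $c(M)\le1$ if and only if $Z(M)$ lies in a translate of $\Sigma$.
\end{enumerate}
\end{proposition}

\pf Both conditions in (i) say that $M$ is an $\Rt$-module.

Suppose $c(M)=1$ and take $I=I_M$. Then $k=1$ and $V(M)=\Rt P\subset L/I$. Since
$\m M\subset I$, this is a quotient of $\Rt/\m\Rt$, so $Z(M)\subset\Sigma$. For
$M=\C+\m\Rt$ we have $I_M=\m\Rt$ and $V(M)=\Rt/\m\Rt$. This proves (ii) and one
direction of (iv).

Suppose $c^*(M)=1$ and take $L=\Rt M$. Then
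$\bigwedge^k(L/I)=(L/I)^\vee\otimes\det(L/I)$, and $P$ corresponds to a linear
form with kernel $M/I$. An element $h\in\Rt$ acts as its trace minus the
transpose of multiplication by $h$. For $h\in\m\Rt$ this transpose kills $P$,
because $\m L\subset M$. So $Z(M)$ lies in a translate of $-\Sigma$.

Now let $Z(M)$ be linear. Then $V(M)=\C P+\g P$, so the $\Rt^\times$-orbit of
$[P]$ is dense in $\PP(V(M))$. Hence this projective space lies in the
Grassmannian of $k$-planes in $L/I$. The members of a linear subspace of a
Grassmannian either contain a common $(k-1)$-plane or lie in a common
$(k+1)$-plane. For a line both hold. The intersection of the modules $gM$,
$g\in\Rt^\times$, is $I_M$, and their sum is $\Rt M$. Thus $c(M)\le1$ or
$c^*(M)\le1$, and both hold if $Z(M)$ has length at most two. This proves (iii).

Finally suppose that $Z(M)$, after a translation, lies in $\Sigma$, and that
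$c(M)\ge2$. Then $c^*(M)=1$, so $Z(M)$ also lies in a translate of $-\Sigma$,
and it has length at least three. The algebra $\Rt/\m\Rt$ is generated by one
element $h$, for instance an affine coordinate on $\PP^1$. On $\Sigma$ we have
$\ell_{h^2}=\ell_h^2$. On a translate of $-\Sigma$ we have
$c_2-\ell_{h^2}=(c_1-\ell_h)^2$ with constants $c_1,c_2$. Adding the two
equations gives
\[
\ell_h^2+(c_1-\ell_h)^2=c_2\qquad\text{on }Z(M).
\]
So the generator $\ell_h$ satisfies a quadratic equation, and $Z(M)$ has length
at most two. This contradiction completes the proof of (iv). \qed

\subsection{The Tau Function}

We view $\Sym(\g)$ as the ring of differential operators with constant
coefficients on $\g$. An {\it exponential polynomial} is a finite sum of
polynomials times exponentials of linear functions.

\begin{proposition}\label{tau}
Let $\NN_0$ be a torsion-free sheaf of rank one on $Y_0$, with $\chi(\NN_0)=0$
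and stalk $M$ at $0$. The determinant of the cohomology of
$\NN_0\otimes\exp z$, $z\in\g$, is up to a unit a non-zero exponential
polynomial $\tau(z)$. The annihilator of $\tau$ in $\Sym(\g)$ is the ideal of a
translate of $Z(M)$.
\end{proposition}

\pf Replacing the stalk $M$ by $I$ or by $L$ gives sheaves
${\mathcal I}\subset\NN_0\subset{\mathcal K}$, which are direct images of line
bundles on $\PP^1$. Since $\chi({\mathcal I})=-k\le0$, we have
$H^0({\mathcal I})=0$ and $\dim H^1({\mathcal I})=k$. Let
$\partial:L/I\to H^1({\mathcal I})$ be the connecting map. The sheaf
$\NN_0\otimes\exp z$ arises by replacing $M$ by $e^zM$, so its cohomology is
that of the complex $\partial:e^zM/I\to H^1({\mathcal I})$. The determinant is
\[
\tau(z)=\Phi(e^zP),\qquad\Phi={\textstyle\bigwedge^k}\partial .
\]
An operator $G\in\Sym(\g)$ kills $\tau$ exactly when $\Phi$ vanishes on the
submodule generated by $GP$. Every non-zero submodule of $V(M)$ contains a
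common eigenvector for $\Rt$. So it suffices to show that $\Phi$ vanishes on no
common eigenvector in $\bigwedge^k(L/I)$.

Consider first $\bigwedge^j(\C[x]/x^n)$. It is generated under $\C[x]$ by
$1\wedge x\wedge\dots\wedge x^{j-1}$, since every alternating polynomial is the
Vandermonde determinant times a polynomial in the power sums. It is self-dual,
by the pairing that takes the coefficient of $x^{n-1}$ in a product. Hence it
has only one common eigenline, spanned by $x^{n-j}\wedge\dots\wedge x^{n-1}$. The
idempotents of $\Rt$ split $\bigwedge^k(L/I)$ into tensor products of such
modules. So each common eigenvector is the Pl\"ucker vector of an $\Rt$-submodule
of $L/I$. The corresponding sheaf is the direct image of $\OO_{\PP^1}(-1)$. It
has no cohomology, so $\Phi$ does not vanish on that vector. \qed

\section{Limits of Theta Functions}\label{S4}

We return to a one-dimensional base and to the notation of Section \ref{S2}. Let
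$\bar\OO=\bigcup_n\C\{t^{1/n}\}$, and let $\bar K$ be its field of fractions. A
{\it nearby point} of $X$ is a section $y$ of $X$, defined after a base change,
with $y(0)=0$.

\subsection{Limits of Line Bundles}

Let $\LL$ be a line bundle on $Y_{\bar K}$. By Fact \ref{AKfact} it extends,
after a base change, to a sheaf $\NN$ on $Y$ that is flat over $\Delta$ and has
a torsion-free central fiber. That fiber is unique up to isomorphism. We call
its stalk at $0$ the {\it limit} $M(\LL)$, and write $c(\LL)$ for $c(M(\LL))$.

A bundle ${\mathcal E}$ extends to a line bundle on $Y$ if and only if
$M({\mathcal E})\cong R$, and then $M(\LL\otimes{\mathcal E})\cong M(\LL)$. Since
$\NN$ is Cohen--Macaulay, its $\omega$-dual is flat and commutes with
restriction to $Y_0$. Thus
\begin{equation}\label{dual}
M(\omega\otimes\LL^{-1})\cong\Hom(M(\LL),\omega_{C}).
\end{equation}
Let $\varpi_i\in\Rt$ be a uniformizer on the $i$-th branch and $1$ on the
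others.

\begin{lemma}\label{point}
Let $M=M(\LL)$. For each nearby point $y$, the limit of $\LL(-y)$ is a submodule
of colength one in $M$. In particular $c(\LL(-y))\ge c(\LL)-1$. For each $i$ one
can choose $y$ such that this submodule is $M\cap\varpi_i\Rt M$.
\end{lemma}

\pf The quotient of $y^*\NN$ by its torsion is free of rank one over $\OO$. The
kernel of the map from $\NN$ to this quotient is a flat extension of $\LL(-y)$.
Its central fiber has as stalk the kernel $M_1$ of a surjection $M\to\C$. As
$I_{M_1}\subset I_M$, the inequality follows.

Let $n_0,\dots,n_l$ generate the stalk of $\NN$. The values of the surjection on
these generators are given by the limit along $y$ of the meromorphic map
$[n_0:\dots:n_l]$ from $X$ to $\PP^l$. In the same way, the surjection
$M\to\Rt M/\varpi_i\Rt M$ is given by the limit $q$ of this map along the $i$-th
branch of $C$. The point $(0,q)$ lies on the closure of the graph, which is an
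irreducible surface. Choose a germ of a curve on that surface through $(0,q)$ on
which $t$ does not vanish identically. After a base change it is the required
nearby point. \qed

\begin{corollary}\label{steer} \mbox{}
\begin{enumerate}
\item If $c(\LL)=k$, there are nearby points with
$c(\LL(-y_1-\dots-y_k))=0$.
\item The module $\C+\m\Rt$ is a limit.
\end{enumerate}
\end{corollary}

\pf (i) If $c(M)>0$, then $I_M\subset\varpi_i\Rt M$ for some $i$. The submodule
$M_1=M\cap\varpi_i\Rt M$ then has $I_{M_1}=I_M$, so $c(M_1)=c(M)-1$.

(ii) By Lemma \ref{point} and \eqref{dual}, if $M$ is a limit, then so is the
strictly larger module $M+\varpi_i^{-1}I_M$. Suppose that
$R\subset M\subsetneq\C+\m\Rt$. Then $I_M\subsetneq\m\Rt$, so
$\varpi_i^{-1}I_M\subset\m\Rt$ for some $i$. Starting from $M=R$ we therefore
reach $\C+\m\Rt$ in finitely many steps. \qed

\subsection{The Heat Equation}

Put $\WW=\Q^\delta\times\bar\OO^\delta$ and fix a branch of $\log t$. For
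$w=(\nu,w_0)\in\WW$ let $p(w)$ be the class of $\Omega\nu+w_0$ in
$\C^\delta/(\Z^\delta+\Omega\Z^\delta)$. This defines a surjective homomorphism
\[
p:\WW\longrightarrow\Pic^0(Y_{\bar K}).
\]
Indeed, the holomorphic vectors $w_0$ give exactly the sections of
$\Pic^0(Y^{ss}/\Delta)$, which is the identity component of the N\'eron model
\cite[9.7]{BLR}. Every point has a multiple in this component, and the torsion
points are the $p(\nu,w_0)$ with $w_0\in\Q^\delta$. Using $\Omega'$ we define
$p'$ on the same group $\WW$.

By Riemann's theorem there is a theta characteristic $\kappa$ on $Y_{\bar K}$
such that Riemann's theta function has the same divisor as the determinant of
the cohomology of $\kappa\otimes\LL$, $\LL\in J_t$. Define
\[
M_w=M(\kappa\otimes p(w)),\qquad M'_w=M(\kappa'\otimes p'(w)).
\]
A twist by $\OO(\sigma)$ does not change a limit, so every limit occurs among
the $M_w$.

\begin{theorem}\label{heat}
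For all $w\in\WW$ we have, up to translations,
\[
Z(M'_w)=Z(M_w)=-Z(M_{-w}).
\]
\end{theorem}

\pf We join the two period matrices by a segment and consider
\[
\vartheta_w(t,\lambda,z)=\sum_{n\in\Z^\delta+\nu}
\exp\Big(\pi i\,n^t(\Omega+\lambda\Xi)n+2\pi i\,n^t(w_0+Qz)\Big).
\]
Here $z\in\C^\delta$, and $\lambda$ lies in a small connected neighbourhood of
$[0,1]$ in $\C$. By \eqref{orbit} and convexity, $\Imag(\Omega+\lambda\Xi)$ is
bounded below by a fixed positive definite matrix for small $t$. After a base
change each term is $t^{n^tNn/2}$ times a holomorphic function, with a
non-negative integer exponent. So the series converges locally uniformly, and
$\vartheta_w$ is holomorphic, also at $t=0$. Write
\[
\vartheta_w=t^q\,\vartheta(\lambda,z)+O(t^{q+1}),\qquad\vartheta\not\equiv0 .
\]

\noindent{\bf The annihilator does not depend on $\lambda$.} Differentiating
term by term and using $\Xi=QBQ^t$, we obtain
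\[
4\pi i\,\frac{\partial\vartheta_w}{\partial\lambda}
=\sum_{j,k}B_{jk}(t)\frac{\partial^2\vartheta_w}{\partial z_j\partial z_k}.
\]
Because $B$ is holomorphic, $\vartheta$ satisfies the same equation with the
constant matrix $B(0)$. So does $G\vartheta$, for any $G\in\Sym(\g)$. If
$G\vartheta$ vanishes identically in $z$ for one value of $\lambda$, then all
its $\lambda$-derivatives vanish there, so it vanishes for all $\lambda$. Hence
$\vartheta(0,\cdot)$ and $\vartheta(1,\cdot)$ are both non-zero and have the
same annihilator.

\medskip\noindent{\bf The end points are tau functions.} Let $\NN$ be the flat
extension of $\kappa\otimes p(w)$. The direct image of $\NN\otimes\exp z$ is
locally, in $(t,z)$, a complex of two free modules of the same rank. For $t\ne0$
its determinant has the same divisor as $\vartheta_w(t,0,z)$, by Riemann's
theorem. For $t=0$ it is a unit times the function $\tau\not\equiv0$ of
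Proposition \ref{tau}. So $\vartheta_w(t,0,z)$ is the product of this
determinant, $t^q$ and a unit. It follows that $\vartheta(0,\cdot)/\tau$ is an
entire function without zeros.

Only the terms with $n^tNn\le2q$ contribute to $\vartheta(0,\cdot)$. Each
contributes a polynomial of degree at most $q$ times $\exp(2\pi i\,n^tQ(0)z)$.
For these terms $Nn$ takes finitely many values, and by \eqref{kerN} so does
$n^tQ(0)$. Thus $\vartheta(0,\cdot)$ is an exponential polynomial. By Hadamard's
factorization theorem, applied on general lines, an entire quotient of two
exponential polynomials without zeros is the exponential of an affine linear
function. Hence the annihilator of $\vartheta(0,\cdot)$ defines a translate of
$Z(M_w)$.

The same argument on $Y'$ shows that the annihilator of $\vartheta(1,\cdot)$
defines a translate of $Z(M'_w)$. This gives the first equality. The second
follows from $\vartheta_{-w}(t,0,z)=\vartheta_w(t,0,-z)$. \qed

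\subsection{The Abel Curve}\label{abel}

The following sets take the place of $W_{g-1}$ and $W_{g-2}$:
\[
\Theta_j=\{w\in\WW\mid c(M_w)\ge j\},\qquad j=1,2 .
\]

\begin{proposition}\label{sign}
We have $\Theta'_1=\Theta_1=-\Theta_1$, and $\Theta'_2=\varepsilon\Theta_2$ for
a sign $\varepsilon$.
\end{proposition}

\pf The first assertion follows from Theorem \ref{heat} and Proposition
\ref{linear}~(i). By Corollary \ref{steer}~(ii) and Proposition
\ref{linear}~(ii) there is a $w$ such that $Z(M'_w)$ is a translate of
$\Sigma'$. Then $Z(M_w)$ is linear, so $\Sigma'$ lies in a translate of
$\varepsilon\Sigma$ for some sign $\varepsilon$. Exchanging the two smoothings
we see that $\Sigma$ and $\Sigma'$ have the same length. So $\Sigma'$ is a
translate of $\varepsilon\Sigma$. Now Theorem \ref{heat} and Proposition
\ref{linear}~(iv) show, for every $w$, that $c(M'_w)\le1$ if and only if
$c(M_{\varepsilon w})\le1$. \qed

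\begin{lemma}\label{perp}
If $c(p(w))\le c(R)-j$, then $w+\Theta_j\not\subset\Theta_1$.
\end{lemma}

\pf Let $k=c(p(w))$. By Corollary \ref{steer}~(i) there are $k$ nearby points
$y_i$ with $c(p(w)(-\sum y_i))=0$. Choose $\xi\in\WW$ such that
$\kappa\otimes p(\xi)=\OO((k+\delta-1)\sigma-\sum y_i)$. Then
$c(M_\xi)\ge c(R)-k\ge j$ by Lemma \ref{point}, whereas $c(M_{w+\xi})=0$. \qed

\medskip
From here on we use that $R$ is Gorenstein. Then $M\mapsto M^*=\Hom(M,R)$ is a
duality on fractional ideals, and $c(R)=\delta$.

\begin{lemma}\label{gor}
If $c(M)\ge\delta-1$, then $M\cong R$ or $M\cong\m$.
\end{lemma}

\pf A general element of $M^*$ generates $\Rt M^*$. Dividing by it we may assume
that $R\subset M^*\subset\Rt$. Then $M\subset R$, and $I_M=(\Rt M^*)^*=I_R$. So
$M$ is an ideal of colength $\delta-c(M)\le1$. \qed

\begin{theorem}\label{curve}
Let $x$ be a nearby point of $X'$, and let $p'(w)=\OO(x-\sigma'_1)$. Then the
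limit of $p(w)$ is $\m$ or $\m^*$.
\end{theorem}

\pf Put $\xi=-w$, so that $p'(\xi)=\OO(\sigma_1'-x)$. By Lemma \ref{point} we
have $\xi+\Theta'_2\subset\Theta'_1$. The limit of $p'(\xi)$ is $\m'$, and
$c(\m')=c(R')-1$. So Lemma \ref{perp}, applied to $X'$, gives
$\xi+\Theta'_1\not\subset\Theta'_1$. By Proposition \ref{sign} these two
statements become
\[
\varepsilon\xi+\Theta_2\subset\Theta_1,\qquad
\varepsilon\xi+\Theta_1\not\subset\Theta_1 .
\]
By the first one and Lemma \ref{perp}, $c(p(\varepsilon\xi))\ge\delta-1$. By the
second one, $p(\varepsilon\xi)$ does not extend to a line bundle on $Y$. So its
limit is $\m$ by Lemma \ref{gor}, and that of its inverse is $\m^*$ by
\eqref{dual}. \qed

\section{Construction of the Isomorphism}\label{S5}

Now $S$ is again an arbitrary normal germ.

\subsection{A Map to the Jacobian}

Let $e$ be a basis of $E$. By Corollary \ref{global} there is a vector $\theta'$
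of differentials on $Y'$, with poles only along $\sigma'$, that has the same
periods as $e$. Define
\[
u(x)=\exp\int_{\sigma'_1}^x\theta'\in J ,
\]
where the path lies in the smooth part of a fiber of $Y'$ and avoids $\sigma'$.
Such paths exist because the fibers are integral. Over $S^*$ the value does not
depend on the path, and by continuity it does not anywhere. So $u$ is a
holomorphic map over $S$, defined on $X'$ outside the critical locus. On the
homology of the Milnor fiber it induces
$\varphi:H_1(F')\to H_1(F)\subset H_1(J_s)$.

\begin{lemma}\label{arcs}
Let $x:(\Delta,0)\to(X',0)$ be a holomorphic germ such that $f'\circ x$ is an
arc. Then the limit of $u(x(t))$ in $\bar J$ is a sheaf with stalk $\m$ or
$\m^*$.
\end{lemma}

\pf Pull back both families along the arc. Then $x$ is a nearby point. Choose
$w=(\nu,w_0)$ with $p'(w)=\OO(x-\sigma'_1)$. By Theorem \ref{curve} it is enough
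to show that $u(x)=p(w)\otimes\exp z(t)$ with $z(t)$ holomorphic at $0$.

The matrix $A=(\Imag\Omega')^{-1}$ is single-valued and bounded, by
\eqref{orbit}. For $t\neq0$ and $y\in Y'_t\setminus\sigma'$ put
$\zeta=\int_{\sigma'_1}^yv'$ and
\[
H(y)=\int_{\sigma'_1}^y\theta'-Q^{-1}\zeta+BQ^tA\,\Imag\zeta ,
\]
with both integrals taken along the same path. If the path is changed by a
cycle, then $\zeta$ changes by some $m+\Omega'n$ with $m,n\in\Z^\delta$, and $H$
changes by
\[
Q^{-1}(m+\Omega n)-Q^{-1}(m+\Omega'n)+Q^{-1}\Xi n=0 .
\]
So $H$ is single-valued, and it is harmonic on each fiber. The points of
$\partial X'_t$ can be reached by paths of bounded length in a fixed compact
subset of $U'\setminus\sigma'$. Along these paths $\int\theta'$ and
$Q^{-1}\zeta=\int e'$ are bounded as $t\to0$. Since $B$, $Q$ and $A$ are
bounded, $H$ is bounded on $\partial X'_t$ uniformly in $t$. By the maximum
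principle it is uniformly bounded on $X'_t$.

For $y=x(t)$ choose the path such that $\zeta=\Omega'\nu+w_0$. Then
$A\Imag\zeta=\nu+A\Imag w_0$, and we get
\[
Q\int_{\sigma'_1}^{x(t)}\theta'=\Omega\nu+w_0+Qz(t),\qquad
z(t):=H(x(t))-BQ^tA\,\Imag w_0 .
\]
By its definition $z$ is bounded and, after a base change, single-valued. By the
first equation it is holomorphic for $t\ne0$. So it is holomorphic at $0$. \qed

\begin{proposition}\label{ext}
The map $u$ extends to a holomorphic map $(X',0)\to\bar J$.
\end{proposition}

\pf The space $X'$ is normal, $u$ is defined outside a subset of codimension
two, and $\bar J$ is projective over $S$. By Levi's extension theorem $u$ is
meromorphic. Let $\Gamma\subset X'\times_S\bar J$ be the closure of its graph,
and let $\Gamma_0\subset\bar J_0$ be the fiber of $\Gamma$ over $0\in X'$. Every
point of $\Gamma_0$ can be reached by a holomorphic disk in $\Gamma$ whose other
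points lie over $S^*$. By Lemma \ref{arcs} it is therefore a sheaf with stalk
$\m$ or $\m^*$.

The sheaves in $\bar J_0$ with a given stalk $M$ form one $J_0$-orbit, which is
isomorphic to the affine variety $\Rt^\times/\End(M)^\times$. Since
$\End(\m)=\End(\m^*)$, our two orbits have the same dimension, so neither meets
the boundary of the other. Hence each irreducible component of the projective
variety $\Gamma_0$ lies in one affine orbit and is a point. So $\Gamma\to X'$ is
finite and bimeromorphic near $0$. As $X'$ is normal, it is an isomorphism. \qed

\subsection{Proof of the Main Theorem}

Replacing $\varphi$ and its extension by their negatives replaces $u$ by its
inverse. So by \eqref{dual} we may assume that $u(0)$ has stalk $\m$. Then $u(0)$
is the ideal sheaf of $0$ twisted by a line bundle. For large $n$ we can
therefore write $u(0)={\mathcal I}_Z(n\sigma)$, where $Z$ consists of the reduced
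point $0$ and $n-1$ distinct smooth points of $Y_0$.

By Fact \ref{AKfact} the germ $u$ lifts to a map
$(X',0)\to(\operatorname{Hilb}^n(Y/S),Z)$. Near $Z$ the Hilbert scheme is the
fibered product over $S$ of neighbourhoods of the $n$ points of $Z$. So we
obtain a map $\psi:(X',0)\to(X,0)$ and maps $d_1,\dots,d_{n-1}$ to
neighbourhoods of smooth points, all over $S$, such that over $S^*$
\[
u(x)=\OO\Big(n\sigma-\psi(x)-\sum_jd_j(x)\Big).
\]
Each $d_j$ maps the Milnor fiber into a disk. Hence $\varphi=u_*=-\psi_*$.

It remains to show that $\psi$ is an isomorphism. For $x\in C'\setminus\{0\}$
the sheaf $u(x)$ is invertible, so $\psi(x)\ne0$. Thus $\psi$ is finite. Pull it
back along one arc. The Milnor fiber does not depend on the real analytic
function used to cut it out \cite[Ch.~2]{Lo}, so the preimage of a small Milnor
representative of $X$ is one of $X'$. Hence $\psi$ induces a proper branched
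covering $F'\to F$, say of degree $d$. Both surfaces have Euler characteristic
$1-\mu$, and the Riemann--Hurwitz formula gives $1-\mu\le d(1-\mu)$. For
$\mu\ge2$ this forces $d=1$. For $\mu=1$ both are annuli and $\psi_*$ is
multiplication by $\pm d$, so again $d=1$.

Over the arc, $\psi$ is thus a finite bimeromorphic map of normal surfaces, and
hence an isomorphism. In particular it is an isomorphism $C'\to C$. Since $X'$
and $X$ are flat over $S$, the map $\psi$ itself is an isomorphism. This proves
Theorem \ref{main}. \qed

\section{Gorenstein Singularities}\label{S6}

\subsection{The Invariant}

\begin{corollary}\label{normal}
Let $(X,0)$ be a normal Gorenstein singularity of dimension $n\ge2$. Let
$f:(X,0)\to(\C^{n-1},0)$ be a map whose zero fiber is a reduced curve, for
example a general linear projection. Then the period data of $f$ determine the
pair $(X,f)$ up to isomorphism.
\end{corollary}

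\pf As $X$ is Cohen--Macaulay, $f$ is flat, and its zero fiber is Gorenstein.
The singular locus of $X$ has dimension at most $n-2$, so the general fiber
misses it and is smooth by Sard's theorem. Thus Theorem \ref{main} applies. For
a general linear projection the zero fiber is a Cohen--Macaulay curve that is
smooth away from $0$ by Bertini's theorem, so it is reduced. \qed

\medskip
This covers all normal complete intersection singularities, whether isolated or
not. It also applies with $X=\C^n$ and $f=(g,x_3,\dots,x_n)$, for any reduced
germ $g$ in general coordinates. So $g$ is determined up to right-equivalence by
the period data of its family of plane sections.

For $X=\C^2$ the sections of $\omega_{X/S}$ are the forms $h\,dx\wedge dy/df$,
and $\Lambda$ is the classical Brieskorn lattice. The variation is inverse to
the Seifert form, which determines the intersection form. In this case Theorem
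\ref{main} gives the injectivity of the period map for marked singularities
\cite[Conjecture 5.3]{He11} in two variables. The nearby fundamental groups of
\cite{Ka}, with their monodromy and their MHS for all choices of base vectors,
are constructed from the germ $f$. So they too are determined by the periods of
ordinary line integrals.

\subsection{An Example}

We show that the Gorenstein hypothesis is needed. Let $X$ be the cone over the
rational normal curve of degree four, and let $f$ be a linear form that cuts
this curve in four distinct points. Then $C$ is the union of the four coordinate
axes in $\C^4$, which is not Gorenstein. On the minimal resolution, the zero
divisor of $f$ is the exceptional $\PP^1$ together with four transversal disks,
all with multiplicity one.

So $F$ is a sphere with four holes, its intersection form is zero, and the
monodromy is the product of the Dehn twists along the four boundary circles. All
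periods are boundary periods. By the proof of Lemma \ref{restrict},
$\Lambda=\OO\otimes H^1(F)$. The period data are therefore the same for all
choices of $f$. But an isomorphism of two such smoothings lifts to the minimal
resolutions, and so it induces a projective equivalence of the two sets of four
points. Hence the cross-ratio is a modulus that the period data do not see.

The variation cannot be replaced by the monodromy on homology either. For the
smoothings $xy=t^k$ of a node, $H_1(F)=\Z$, the intersection form is zero, the
monodromy is trivial and $\Lambda=\OO\cdot[dx/x]$. Only the variation, which is
multiplication by $\pm k$, distinguishes them.

\end{document}
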